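\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\SG}{\mathcal{SG}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}{Conjecture}

\title[Random matrix statistics for resonances]{Random matrix statistics for the resonances of negatively curved manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

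\begin{abstract}
Random matrix theory predicts universal laws for the resonances of chaotic scattering systems. We prove such laws for almost every negatively curved metric on a manifold with $\kappa$ hyperbolic cusps, in any dimension. In a wide vertical strip, the resonances at distance more than $\alpha$ from the spectrum have an asymptotic density, which is equivalent to $\kappa/4\pi\alpha$ as $\alpha\to0$. In the same regime, all their correlation functions converge to those of truncated matrices of the Circular Orthogonal Ensemble. With one cusp, the limit is the determinantal process of the Bergman kernel.

The main step is an almost sure Lindel\"of bound for the scattering matrix, which extends its expansion over scattered geodesics to the whole physical half plane.
\end{abstract}

\maketitle

Let $(M,g)$ be a complete connected manifold of dimension $d+1$ and negative sectional curvature, made of a compact piece and $\kappa\geq1$ real hyperbolic cusps. We denote by $\mathcal{G}(M)$ the set of such metrics. The continuous spectrum of the Laplacian is described by the \emph{scattering matrix} $\phi(s)$, a symmetric meromorphic $\kappa\times\kappa$ matrix, unitary on $\{\Re s=d/2\}$ \cite{Mul}. The \emph{resonances} are the poles of $\varphi=\det\phi$ in $\{\Re s<d/2\}$. We record the resonance $d/2-\sigma+it$ as the point $z=\sigma+it$ of $\C_+=\{\Re z>0\}$, and call $\sigma$ its \emph{width}. By the functional equation, these points form the set $\mathcal{Z}$ of zeroes of $\varphi(d/2+z)$ in $\C_+$. Counting with multiplicity, let
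\[
N(\alpha,\beta;T)=\#\{z\in\mathcal{Z}\ |\ \alpha\leq\Re z\leq\beta,\ 0\leq\Im z\leq T\}.
\]

In constant curvature the widths are bounded, and their sum up to height $T$ is equivalent to $\frac{\kappa d}{4\pi}T\log T$. Moreover $N(\alpha,\beta;T)=\OO(T)$ when $\alpha>d/2-1/4$. These results are due to Selberg \cite{Sel} for surfaces and to Kelmer \cite{Kel} in general. In variable curvature, Bonthonneau \cite{Bon} expanded $\phi(s)$ in Dirichlet series in a half plane $\{\Re s>\delta_g\}$, where $\delta_g>d/2$ is a topological pressure. He deduced that, generically, the resonances lie either in a strip or beyond every logarithmic curve. He then showed \cite{Bon2} that the widths in the strip again add up to a multiple of $T\log T$.

These results do not say how the resonances are distributed inside the strip. For congruence surfaces this is a question about zeroes of Dirichlet $L$-functions. For typical metrics there is a prediction from physics, where cusp surfaces have been a model of chaotic scattering since Gutzwiller \cite{Gut}. The resonances should behave like the eigenvalues of a large random symmetric unitary matrix with $\kappa$ rows and columns removed. In particular, the density of the widths should have a tail in $\sigma^{-2}$; see \cite{FS,ZS}.

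To describe the limit of this model, let $\bG(z)$, $z\in\C_+$, be the symmetric $\kappa\times\kappa$ matrix whose entries $\bG_{ij}$, $i\leq j$, are independent centred complex Gaussian analytic functions with
\[
\E\,\bG_{ij}(z)\overline{\bG_{ij}(z')}=\frac{1+\delta_{ij}}{z+\overline{z'}},\qquad \E\,\bG_{ij}(z)\bG_{ij}(z')=0 .
\]
Let $\Xi_\kappa$ be the set of zeroes of $\det\bG$. Up to a Cayley transform, it is the limiting eigenvalue process of the truncated Circular Orthogonal Ensemble (appendix \ref{app}).

Below, \emph{almost every metric} means the following. We start from an arbitrary $g_0\in\mathcal{G}(M)$ and multiply it by a small random $C^\infty$ conformal factor, equal to $1$ outside a compact set and defined in \eqref{eq:model}. The statement then holds with probability one. In particular, it holds for a $C^\infty$-dense subset of $\mathcal{G}(M)$.

\begin{theorem}\label{thm:main}
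Almost every $g\in\mathcal{G}(M)$ has the following properties.
\begin{enumerate}[\upshape(I)]
\item There is a continuous non-increasing function $n_g$ on $(0,\infty)$, vanishing for large arguments, such that for all $0<\alpha<\beta<\infty$,
\[
N(\alpha,\beta;T)=\big(n_g(\alpha)-n_g(\beta)\big)T+o(T).
\]
It is strictly decreasing on $(0,\delta_g-d/2]$.
\item As $\alpha\to0$,
\[
n_g(\alpha)\sim\frac{\kappa}{4\pi\alpha}.
\]
\item Let $t$ be uniformly distributed in $[T,2T]$. As $T\to\infty$ and then $\alpha\to0$, the point process $\alpha^{-1}(\mathcal{Z}-it)$ converges to $\Xi_\kappa$, in law and in the sense of correlation measures of all orders.
\item In particular, if $\kappa=1$, then for $n\geq1$ and $F\in C_c(\C_+^n)$,
\begin{multline*}
\lim_{\alpha\to0}\lim_{T\to\infty}\frac1T\int_T^{2T}\sum_{z_1,\dots,z_n}F\Big(\frac{z_1-it}{\alpha},\dots,\frac{z_n-it}{\alpha}\Big)dt\\
=\int_{\C_+^n}F(z_1,\dots,z_n)\det\Big[\frac{1}{\pi(z_j+\overline{z_k})^2}\Big]_{j,k\leq n}d^2z_1\cdots d^2z_n ,
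\end{multline*}
where the sum is over $n$-tuples of distinct members of the multiset $\mathcal{Z}$.
\end{enumerate}
\end{theorem}

The metric is fixed in these limits, and the only average is over the frequency. The laws in (II)--(IV) depend neither on the metric nor on the dimension. An exceptional set is unavoidable: on a congruence surface, the zeroes of the Riemann zeta function already give $N(1/4,1/2;T)\geq T\log T/C$.

As far as we know, Theorem \ref{thm:main} is the first proof of random matrix correlation functions for the resonances of a fixed Riemannian manifold. The closest rigorous results we know of concern smoothed eigenvalue counts, for random surfaces of growing genus \cite{Rud} and for randomly perturbed semi-classical operators \cite{Moy}.

The theorem has two limitations. It says nothing about constant curvature metrics. Also, because of the order of the limits, it does not reach the microscopic scale $\alpha\asymp T^{-d}$, where most resonances are expected to lie. Observe however that integrating $\sigma\cdot\kappa/4\pi\sigma^2$ from $T^{-d}$ to $1$ gives exactly the factor $\frac{\kappa d}{4\pi}\log T$ of Selberg and Kelmer. This suggests:

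\begin{conjecture}
For almost every metric, the convergence in \textup{(III)} holds whenever $\alpha\to0$ and $\alpha T^d\to\infty$.
\end{conjecture}

The difficulty in Theorem \ref{thm:main} is that the zeroes lie where the Dirichlet series diverge. These series run over the set $\SG_{ij}$ of geodesics $c$ going from cusp $i$ to cusp $j$. Each $c$ has a sojourn time $\T(c)$, a weight $w(c)$ and a size $|c|$ comparable to its length, all defined in section \ref{sec:prelim}. Our main tool is the following.

\begin{theorem}\label{thm:lindelof}
For almost every $g\in\mathcal{G}(M)$, the following holds for all $\lambda,\epsilon>0$. Let $s=d/2+z$ and $z=\sigma+it$, with $\sigma$ in a compact subset of $(0,\infty)$ and $t\to+\infty$. Then
\[
\phi(s)=\OO(t^{-d/2+\epsilon}),
\]
and
\[
\phi_{ij}(s)=\Big(\frac{\pi}{s}\Big)^{d/2}\bigg[\sum_{c\in\SG_{ij},\ |c|\leq\lambda\log t}w(c)e^{-z\T(c)}+\OO\big(t^{\epsilon-1}+t^{\epsilon-\lambda\sigma/2}\big)\bigg].
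\]
\end{theorem}

The exponent $d/2$ is optimal, by Theorem \ref{thm:law} below. For cusp surfaces, Dyatlov \cite{Dya} proved that $\phi$ tends to $0$ on such vertical lines, and asked for an effective bound. For the modular surface, the bound above is equivalent to the Lindel\"of hypothesis in the range $\sigma>1/4$, and it is false for $\sigma<1/4$.

The proof justifies a weak form of the \emph{diagonal approximation} of Berry \cite{Ber}, used in scattering theory by Bl\"umel and Smilansky \cite{BS}, for times up to any multiple of $\log t$. Averaging over the metric destroys the interference between two geodesics, unless they draw almost the same picture in $M$. Such pairs exist, for instance those of Sieber and Richter \cite{SR}. We show that their total weight grows subexponentially. The perturbation cannot tell apart the deep excursions in a cusp, but these are harmless because parabolic subgroups have critical exponent $d/2$.

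The passage from a Dirichlet series to a random model and its zeroes follows the classical scheme of Bohr and Jessen; see \cite{JT,Bag}, and \cite{IR} for a related use of independent phases in semi-classical analysis. Gaussian scaling limits of random Dirichlet series were found by Shirai \cite{Shi} and by Buraczewski, Dong, Iksanov and Marynych \cite{BDIM}.

In section \ref{sec:prelim} we define the random metrics and state what we use from \cite{Bon}. Section \ref{sec:geod} contains the geometric estimates, and section \ref{sec:average} the averaging over the metric. Theorem \ref{thm:lindelof} is proved in section \ref{sec:param}, and Theorem \ref{thm:main} in section \ref{sec:appl}. Appendix \ref{app} relates $\Xi_\kappa$ to random matrices.

\setcounter{section}{-1}
\section{Preliminaries}\label{sec:prelim}

\subsection{Random metrics}
Fix $g_0\in\mathcal{G}(M)$. Its cusps are $Z_i=(a_i,\infty)\times\R^d/\Lambda_i$ with the metric $y^{-2}(dy^2+d\theta^2)$, where the lattices $\Lambda_i$ have covolume $1$. Let $M(b)$ be the complement of $\{y>b\}$. Choose $a>\max(1,a_1,\dots,a_\kappa)$ and put
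\[
K_0=M(a),\qquad K=M(e^2a),\qquad Y=e^4a .
\]
Take $k_0$ such that $2^{1-k_0}$ is smaller than $1$ and than the injectivity radius on $K$. For $k\geq k_0$, let $\mathcal{N}_k$ be a maximal $2^{-k}$-separated subset of $(K,g_0)$. Fix $\psi\in C_c^\infty((-2,2),[0,1])$ equal to $1$ on $[-3/2,3/2]$. To an index $\nu=(k,x)$ with $x\in\mathcal{N}_k$, said to have \emph{level} $k$, we attach the bump $\psi_\nu=\psi(2^kd_{g_0}(x,\cdot))$. Let
\begin{equation}\label{eq:model}
g_\omega=e^{2h_\omega}g_0,\qquad h_\omega=\varepsilon_0\sum_{\nu=(k,x)}2^{-k^2}\omega_\nu\psi_\nu .
\end{equation}
The $\omega_\nu$ are independent, with a common density in $C^\infty(\R)$ supported in $[-1,1]$.

The bumps of each level have bounded overlap, so $\|h_\omega\|_{C^m}\leq C_m\varepsilon_0$ for all $m$. We fix any $\varepsilon_0>0$ so small that $e^{|h_\omega|}\leq2$ and that the curvatures of all the $g_\omega$ stay in a compact subset of $(-\infty,0)$. The covariant derivatives of the curvature are then uniformly bounded, and $g_\omega=g_0$ on $\{y\geq e^3a\}$.

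Geometric objects refer to $g=g_\omega$ unless $g_0$ is mentioned. In sections \ref{sec:geod} and \ref{sec:average}, the constants $C$, and those implied by $\OO$ and $\asymp$, do not depend on $\omega$.

\subsection{The parametrix}
Let $\Gamma=\pi_1(M)$ act on the universal cover $\tM$. For a parabolic point $p$, let $B_p$ be the horoball at $p$ that lifts $\{y\geq Y\}$, and let $H_p=\partial B_p$. Let $G_p$ be the Busemann function equal to $-\log y$ on $B_p$, and $\bX=\nabla G_p$. The restriction of $\nabla^2G_p$ to $\bX^\perp$ is the unstable solution $\U$ of the Riccati equation. As a function on $SM$, $\U$ is H\"older, and bounded above and below by positive constants. Let $f_{0,p}=1$, and define $F_p$ and $f_{n,p}$, $n\geq1$, vanishing on $B_p$, by
\begin{equation}\label{eq:transport}
2\bX F_p=d-\Delta G_p,\qquad 2\bX f_{n,p}=e^{-F_p}\Delta(e^{F_p}f_{n-1,p}).
\end{equation}
The fields $\nabla G_p$ and $\nabla F_p$ are bounded with all their covariant derivatives. For these facts, see \cite[sections 1.1, 2.1, 2.2 and appendices]{Bon} and \cite[chapter 7]{PPS}. The bounds depend only on the pinching and on the derivatives of the curvature, so they are uniform in $\omega$.

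A \emph{scattered geodesic} $c\in\SG_{ij}$ is the projection of the geodesic from $p$ to $q$, where $p\neq q$ are parabolic points representing $Z_i$ and $Z_j$. We identify $c$ with the $\Gamma$-orbit of $(p,q)$, so that the index set $\SG_{ij}$ does not depend on $\omega$. The reversed geodesic $\bar c$ always differs from $c$. The lift of $c$ meets $H_p$ at a point $x_c^-$ and $H_q$ at a point $x_c^+$. We put
\[
\ell(c)=d(x_c^-,x_c^+)=d(B_p,B_q),\qquad \T(c)=\ell(c)-2\log Y .
\]
The \emph{size} $|c|$ is $d_{g_0}(B_p,B_q)$ rounded up to an integer; it does not depend on $\omega$. We have
\begin{equation}\label{eq:size}
(|c|-1)/2\leq\ell(c)\leq2|c|,\qquad\#\{c\ |\ |c|\leq\tau\}\leq Ce^{C\tau}.
\end{equation}

The only critical point of $G_p$ on $H_q$ is $x_c^+$. The critical value is $\T(c)+\log Y$, and the Hessian is $\partial_\theta^2G_p=Y^{-2}(\U+1)$. With $s=d/2+z$, the formal stationary phase expansion
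\begin{equation}\label{eq:stationary}
Y^{s-d}\int_{H_q}e^{-sG_p+F_p}\sum_n\frac{f_{n,p}}{s^n}\,d\theta\sim\Big(\frac\pi s\Big)^{d/2}w(c)e^{-z\T(c)}\sum_n\frac{A_n(c)}{s^n}
\end{equation}
defines coefficients $A_n(c)$, with $A_0=1$, and a weight $w(c)>0$ given by
\begin{equation}\label{eq:w}
w(c)^2=2^dY^{-d}\,\frac{e^{2F_p-dG_p}}{\det\partial_\theta^2G_p}(x_c^+).
\end{equation}
Here and below, $dG_p$ in an exponent is the product of $d$ and $G_p$. In the notation of \cite{Bon}, $w(c)=a^0(c)e^{-d\T(c)/2}$. We normalize the scattering matrix as
\[
\Phi(z)=(s/\pi)^{d/2}\phi(s).
\]

\begin{theorem*}[{Bonthonneau \cite[Theorem 4, Lemmas 1.5 and 3.4]{Bon}}]
For all $i,j$, the series $\sum_{c\in\SG_{ij}}w(c)e^{-\sigma\T(c)}$ converges for $\sigma>\delta_g-d/2$ and diverges for $\sigma<\delta_g-d/2$. One has $A_n(c)=\OO(|c|^n)$. For every $N$, when $\Re z$ stays in a compact subset of $(\delta_g-d/2,\infty)$ and $|\Im z|\geq1$,
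\begin{equation}\label{eq:param}
\Phi_{ij}(z)=\sum_{n<N}s^{-n}\sum_{c\in\SG_{ij}}A_n(c)w(c)e^{-z\T(c)}+\OO(|s|^{d-N}).
\end{equation}
\end{theorem*}

The height of the horosphere in \eqref{eq:stationary} may be chosen freely in the hyperbolic part of the cusp \cite[section 4.3]{Bon}. We use \eqref{eq:param} for one metric at a time.

Finally, $\phi$ has no non-real pole in $\{\Re s\geq d/2\}$, and the Maass--Selberg relation \cite{Mul} gives
\begin{equation}\label{eq:MS}
\|\phi(d/2+\sigma+it)\|\leq Y^{2\sigma}(1+2\sigma/|t|),\qquad\sigma\geq0,\ t\neq0 .
\end{equation}

\section{Scattered geodesics and their weights}\label{sec:geod}

\subsection{First estimates}
For $x,x'\in\tM$, let $W(x,x')=\exp(-\frac12\int_x^{x'}\Tr\U)$, integrating along the geodesic. This is at most $1$, and it is multiplicative along geodesics. Since $\U$ is bounded and H\"older, moving $x$ and $x'$ by a bounded distance changes $W$ by a bounded factor \cite[Lemma 3.2]{PPS}.

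Fix $o\in\tM$, and parabolic points $p_1,\dots,p_\kappa$ representing the cusps, with stabilizers $\Gamma_1,\dots,\Gamma_\kappa$. For $\gamma\in\Gamma$, write $|\gamma|=d(o,\gamma o)$ and $W(\gamma)=W(o,\gamma o)$.

\begin{lemma}\label{lem:W}
We have $w(c)\asymp W(x_c^-,x_c^+)$ and $w(\bar c)=w(c)$. For $\tau\geq1$,
\begin{equation}\label{eq:sums}
\sum_{\gamma\in\Gamma,\ |\gamma|\leq\tau}W(\gamma)^2\leq C\tau,\qquad\sum_{\gamma\in\Gamma_i,\ |\gamma|\leq\tau}W(\gamma)\leq C\tau .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:transport}, the logarithmic derivative of $e^{2F_p-dG_p}$ along $\bX$ is $-\Tr\U$. So \eqref{eq:w} becomes
\[
w(c)^2=2^dY^{2d}\,W(x_c^-,x_c^+)^2/\det(\U+1),
\]
which gives the first claim. In a parallel frame along $c$, let $\J_u$ be the unstable Jacobi field equal to $1$ at $x_c^-$, and $\J_s$ the stable one equal to $1$ at $x_c^+$. The Wronskian $\J_s^T\J_u'-(\J_s')^T\J_u$ is constant. At $x_c^+$ it equals $(\U+1)\J_u$, so its determinant is $2^dY^{2d}w(c)^{-2}$. Reversing $c$ transposes the Wronskian, whence $w(\bar c)=w(c)$.

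Two solutions of the Riccati equation that are bounded below by a positive constant approach each other exponentially fast. Comparing the spheres centred at $o$ with horospheres, we see that the volume density in polar coordinates is at most $CW(o,\cdot)^{-2}$. Hence $\int_{B(o,\tau+1)}W(o,\cdot)^2\leq C\tau$. Restricting the integral to small disjoint balls around the points $\gamma o$ gives the first sum.

Let $\gamma\in\Gamma_i$ be the translation by $v\in\Lambda_i\setminus\{0\}$, and fix $x\in H_{p_i}$. The segment $[x,\gamma x]$ lies in constant curvature $-1$ and has length $2\log|v|+\OO(1)$. Along it, $\U$ tends exponentially fast to $1$. So $W(\gamma)\asymp|v|^{-d}$, and the second sum follows.
\end{proof}

\subsection{A sum rule}
The next lemma is a version for scattered geodesics of the sum rule of Hannay and Ozorio de Almeida \cite{HO}. Let $C_g=2^d/\vol(SM)$.

\begin{lemma}\label{lem:sumrule}
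For all $i,j$, as $\tau\to\infty$,
\[
\sum_{c\in\SG_{ij},\ \T(c)\leq\tau}w(c)^2\sim C_g\tau .
\]
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small, and let $b_\epsilon$ be the volume of the ball of radius $\epsilon$ in $\R^d$. Let $\Sigma$ be the set of upward unit vectors based on $\{y=Y\}\subset Z_j$ whose momentum conjugate to $\theta$ has norm less than $\epsilon$. It is a transversal to the geodesic flow, with Liouville flux $b_\epsilon$. Successive crossings of $\Sigma$ are at least one unit of time apart.

Let $n(\theta,\tau)$ be the number of crossings, up to time $\tau$, of the geodesic going vertically down from $(Y,\theta)\in Z_i$. The Liouville measure is ergodic and the weak stable foliation is absolutely continuous \cite[chapter 7]{PPS}. The vectors whose forward orbit equidistributes form a union of weak stable leaves of full measure. This set therefore contains almost every point of the torus of downward vectors, which is a transversal to that foliation. By dominated convergence,
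\begin{equation}\label{eq:cross}
\int_{\R^d/\Lambda_i}n(\theta,\tau)\,d\theta\sim\frac{b_\epsilon\,\tau}{\vol(SM)}.
\end{equation}

We now compute the same integral in $\tM$, with $p=p_i$. A crossing corresponds to a class $c=(p,q)\in\SG_{ij}$ and a point $x\in H_q$ at which $\bX$ enters $B_q$ and $|\partial_\theta G_p|<\epsilon$. At such a point, the directions of $p$ and $q$ make an angle $\pi-\OO(\epsilon)$. By comparison with constant curvature, $x$ is at distance $\OO(\epsilon)$ from the geodesic $(p,q)$, hence from $x_c^+$. In particular the crossing happens at time $\ell(c)+\OO(\epsilon)$.

Near $x_c^+$, the map $\partial_\theta G_p$ is a diffeomorphism onto a neighbourhood of $0$, with uniform bounds. So these points $x$ form a set of $d\theta$-measure $(1+\OO(\epsilon))\,b_\epsilon/\det\partial^2_\theta G_p(x_c^+)$ in $H_q$. The field $e^{2F_p-dG_p}\bX$ is divergence free by \eqref{eq:transport}. Its flux through $H_p$ is $d\theta$, and its flux through $H_q$ at the points $x$ is $(1+\OO(\epsilon))Y^{-d}e^{2F_p-dG_p}d\theta$. By \eqref{eq:w}, the class $c$ thus contributes $(1+\OO(\epsilon))2^{-d}b_\epsilon w(c)^2$ to \eqref{eq:cross}. Let $\tau\to\infty$, and then $\epsilon\to0$.
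\end{proof}

\subsection{Geodesics that draw the same picture}
For an $r$-tuple $\bc=(c_1,\dots,c_r)$ of scattered geodesics, put $\T(\bc)=\sum\T(c_l)$, $w(\bc)=\prod w(c_l)$ and $\int_\bc=\sum\int_{c_l}$. We write $\bc\sim_k\bc'$ if
\[
\Big|\int_\bc\psi_\nu-\int_{\bc'}\psi_\nu\Big|\leq2^{-k-2}\quad\text{for every $\nu$ of level $k$.}
\]
This relation is symmetric, and it depends on $\omega$. If $x$ is a point of $\bc'$ in $K$, some $\psi_\nu$ of level $k$ equals $1$ on the ball $B(x,2^{-k-2})$, so that $\int_{\bc'}\psi_\nu\geq2^{-k-1}$. If $\bc\sim_k\bc'$, then $\bc$ must meet the support of $\psi_\nu$. Hence
\begin{equation}\label{eq:close}
\bc\sim_k\bc'\ \Longrightarrow\ \text{each point of $\bc'\cap K$ is within $6\cdot2^{-k}$ of $\bc$.}
\end{equation}

The following is the main geometric estimate of the article.

\begin{proposition}\label{prop:cluster}
For each $r\geq1$ there is $C>0$ such that, for $\tau\geq2$ and $k\geq C\log\tau$,
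\[
\sum_{\bc\sim_k\bc'}w(\bc)w(\bc')\leq\tau^{C(1+\tau/k)},
\]
the sum being over pairs of $r$-tuples whose components have size at most $\tau$.
\end{proposition}

\begin{proof}
Choose $C_0$ such that the geodesic flow at time $u$ is $2^{C_0|u|/2}$-Lipschitz on $S\tM$, and let $L=\min(\tau,k/C_0)$. Choose $R$ such that every point above $K_0$ is within $R$ of $\Gamma o$, and every point of the lift of $\{y=a\}$ at $p_i$ is within $R$ of $\Gamma_io$. We encode geodesics by words, show that related geodesics use few letters, and then sum.

\textbf{1.} Let $c\in\SG_{ij}$ with $|c|\leq\tau$. Parametrize a lift $\tilde c$ so that $\tilde c(0)=x_c^-$. The set $E=\{u\ |\ c(u)\in K_0\}$ is compact and not empty. Let $u_1=\min E$ and $u_*=\max E$. Since $d(\tilde c(u),B_p)=u$, we have $u_1\leq8$, and likewise $\ell(c)-u_*\leq8$. Given $u_n$, if $u_n+L\geq u_*$, we put $u_n'=u_*$ and stop, with $m=n$. Otherwise we put
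\[
u_n'=\max\big(E\cap[0,u_n+L]\big),\qquad u_{n+1}=\min\big(E\cap[u_n+L,\infty)\big).
\]
Then $m\leq1+2\tau/L$. For $n<m$, either $u_n'=u_{n+1}$, or $c$ makes a single excursion in $\{y>a\}$ between these two times. We can therefore choose $\gamma_n,\gamma_n'\in\Gamma$ such that:
\begin{itemize}
\item $\gamma_no$ is within $R$ of $\tilde c(u_n)$, and $\gamma_n'o$ is within $R$ of $\tilde c(u_n')$;
\item $\eta_n=(\gamma_n')^{-1}\gamma_{n+1}$ lies in $\Gamma_1\cup\dots\cup\Gamma_\kappa$ for $n<m$;
\item $\tilde c$ goes from $\gamma_1p_i$ to $\gamma_m'p_j$.
\end{itemize}
Let $\xi_n=\gamma_n^{-1}\gamma_n'$. Then $|\xi_n|,|\eta_n|\leq2\tau+2R$, and $c$ is the class of the pair $(p_i,\ \xi_1\eta_1\cdots\eta_{m-1}\xi_mp_j)$. By Lemma \ref{lem:W} and the properties of $W$,
\begin{equation}\label{eq:mult}
w(c)\leq C^m\prod W(\xi_n)\prod W(\eta_n).
\end{equation}

Fix one such code for each $c$. For a tuple $\bc$, let $\boldsymbol\xi$ be the list of all the letters $\xi_n$ of its components. Let $\boldsymbol\eta$ be the list of the remaining data $(i,j,m,\eta_1,\dots,\eta_{m-1})$ of its components. The pair $(\boldsymbol\xi,\boldsymbol\eta)$ determines $\bc$, and each list has at most $N=r(1+2\tau/L)$ letters. Denote by $W(\boldsymbol\xi)$ and $W(\boldsymbol\eta)$ the products of the weights of the letters. By \eqref{eq:sums},
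\begin{equation}\label{eq:words}
\sum_{\boldsymbol\xi}W(\boldsymbol\xi)^2\leq\tau^{CN},\qquad\sum_{\boldsymbol\eta}W(\boldsymbol\eta)\leq\tau^{CN}.
\end{equation}

\textbf{2.} We claim that, given $\bc$, the letters $\xi_n$ of all the tuples $\bc'\sim_k\bc$ lie in a set of at most $C\tau^2$ elements.

Let $c'$ be a component of such a tuple, and let $u_n,u_n',\gamma_n,\gamma_n'$ come from its code. The arc $c'([u_n,u_n+1])$ starts in $K_0$, so it lies in $K$, and \eqref{eq:close} applies to all its points. Cut the segments $c_l([0,\ell(c_l)])$ into at most $C\tau$ arcs of length at most $1$. The injectivity radius is bounded below near $K$, so each of these arcs has boundedly many lifts that come within distance $1$ of $\tilde c'([u_n,u_n+1])$. By the pigeonhole principle, one such lift passes within $6\cdot2^{-k}$ of two points of $\tilde c'([u_n,u_n+1])$ that are at least $1/C\tau$ apart.

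Let $\tilde c_l$ be the complete geodesic containing this lift. Up to orientation, $\tilde c'$ and $\tilde c_l$ have tangent vectors at distance at most $C\tau2^{-k}$. So for some $v=\OO(\tau)$ and some choice of sign,
\[
d\big(\tilde c'(u_n+u),\tilde c_l(v\pm u)\big)\leq C\tau2^{-k}2^{C_0L/2}\leq C\tau2^{-k/2}\leq1,\qquad0\leq u\leq L,
\]
because $k\geq C\log\tau$. Thus $\gamma_no$ and $\gamma_n'o$ are within $R+2$ of $\tilde c_l(v_1)$ and $\tilde c_l(v_2)$, for some integers $v_1,v_2=\OO(\tau)$. Given $(l,v_1,v_2)$, this leaves boundedly many values for $\gamma_n^{-1}\gamma_n'$, and these values do not depend on the lift $\tilde c_l$. The claim follows.

\textbf{3.} Fix $\boldsymbol\eta$ and $\boldsymbol\eta'$. Join $\boldsymbol\xi$ to $\boldsymbol\xi'$ when $(\boldsymbol\xi,\boldsymbol\eta)$ and $(\boldsymbol\xi',\boldsymbol\eta')$ are the codes of related tuples. By step 2 and symmetry, all degrees in this bipartite graph are at most $(C\tau^2)^N$. Since $2W(\boldsymbol\xi)W(\boldsymbol\xi')\leq W(\boldsymbol\xi)^2+W(\boldsymbol\xi')^2$, the first bound in \eqref{eq:words} shows that the sum of $W(\boldsymbol\xi)W(\boldsymbol\xi')$ over the edges is at most $\tau^{CN}$. Now use \eqref{eq:mult}, and sum over $\boldsymbol\eta,\boldsymbol\eta'$ with the second bound in \eqref{eq:words}. The result is at most $\tau^{CN}$, and $N\leq C(1+\tau/k)$.
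\end{proof}

\section{Averaging over the metric}\label{sec:average}

\subsection{Regularity of the coefficients}
Let $\partial_\nu=\partial/\partial\omega_\nu$, and let $\partial^I$ denote a product of $|I|$ such derivatives. It is essential that they cost only powers of $|c|$.

\begin{lemma}\label{lem:reg}
If $\nu$ has level $k$, then
\begin{equation}\label{eq:variation}
\partial_\nu\T(c)=\varepsilon_02^{-k^2}\int_c\psi_\nu .
\end{equation}
For all $m,n$ there is $C$ such that, for all $c$ and all $|I|\leq m$,
\[
|\partial^I\T(c)|+|\partial^I\log w(c)|+|\partial^IA_n(c)|\leq C|c|^C.
\]
\end{lemma}

\begin{proof}
Fix $p$. The normal exponential map of $H_p$ is a diffeomorphism that depends smoothly on any finite set of parameters $\omega_\nu$. So $G_p$, $F_p$ and $f_{n,p}$ are jointly smooth in $x$ and these parameters. Let $\langle x\rangle=1+d_{g_0}(x,B_p)$. Let $\mathcal{S}_m$ be the class of tensor fields $f(x,\omega)$ such that, outside $B_p$,
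\[
|\nabla^l\partial^If|\leq C_l\langle x\rangle^{C_l}\quad\text{for all $l\geq0$ and $|I|\leq m$,}
\]
where $\nabla$ is the connection of $g_0$. We know that $G_p,\bX\in\mathcal{S}_0$.

Suppose that $\bX f=v$, with $f$ and $v$ vanishing on $B_p$. We claim that
\begin{equation}\label{eq:Sm}
\bX,v\in\mathcal{S}_m\ \Longrightarrow\ f\in\mathcal{S}_m .
\end{equation}
Since $G_p$ is convex, the backward flow $e^{-u\bX}$, $u\geq0$, is $1$-Lipschitz. Its higher derivatives are bounded for $u\leq1$. By the chain rule and induction on $l$, its derivatives of order $l$ are then $\OO((1+u)^{l-1})$. We have $f(x)=\int_0^\infty v(e^{-u\bX}x)\,du$, and the integrand vanishes for $u\geq2\langle x\rangle$. This proves \eqref{eq:Sm} for $m=0$. The general case follows by induction on $|I|$, because $\bX\partial^If-\partial^Iv$ is a combination of terms $(\partial^{I'}\bX)\partial^{I''}f$ with $|I'|\leq|I|$ and $|I''|<|I|$.

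Differentiating the eikonal equation $|\nabla^{g_0}G_p|_{g_0}^2=e^{2h_\omega}$ gives
\begin{equation}\label{eq:eikonal}
\bX\,\partial_\nu G_p=\varepsilon_02^{-k^2}\psi_\nu .
\end{equation}
The right hand side is bounded in every $C^l$, uniformly in $\nu$. If $\bX\in\mathcal{S}_m$, then \eqref{eq:Sm} gives $G_p\in\mathcal{S}_{m+1}$, and so $\bX=e^{-2h_\omega}\nabla^{g_0}G_p\in\mathcal{S}_{m+1}$. Hence $G_p$ and $\bX$ belong to every $\mathcal{S}_m$. By \eqref{eq:transport} and \eqref{eq:Sm}, so do $F_p$ and $f_{n,p}$.

The horosphere $H_q$ and its coordinate $\theta$ do not depend on $\omega$. As $\T(c)+\log Y$ is the critical value of $G_p$ on $H_q$, \eqref{eq:eikonal} gives \eqref{eq:variation}. At $x_c^+$ we have $\langle x\rangle\leq C|c|$ and $\partial_\theta^2G_p\geq Y^{-2}$. By implicit differentiation, the $\omega$-derivatives of $x_c^+$ are bounded by powers of $|c|$. Finally, $w(c)$ is given by \eqref{eq:w}, and $A_n(c)$ is a universal polynomial in $(\partial_\theta^2G_p)^{-1}$ and in the $\theta$-jets of $G_p,F_p,f_{1,p},\dots,f_{n,p}$ at $x_c^+$. The bounds follow.
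\end{proof}

\begin{lemma}\label{lem:indep}
Almost surely, the sojourn times of the unoriented scattered geodesics are linearly independent over $\mathbb{Q}$.
\end{lemma}

\begin{proof}
Let $\Theta=\sum m_l\T(c_l)$ be a finite sum, with non-zero integers $m_l$ and distinct unoriented geodesics $c_l$. For each $\omega$, the geodesic $c_1$ contains an arc in $K$ that the others do not meet. So some $\psi_\nu$ has a positive integral on $c_1$ and vanishes on the others, and $\partial_\nu\Theta(\omega)\neq0$ by \eqref{eq:variation}. Thus $\{\Theta=0\}$ is covered by the countably many sets $\{\Theta=0,\ \partial_\nu\Theta\neq0\}$. Each is null by Fubini's theorem, and there are countably many $\Theta$.
\end{proof}

\subsection{Moments}
Fix $A>0$ and $r\geq1$, and let $T\to\infty$. We consider only geodesics with $|c|\leq A\log T$, and we choose
\[
k=\lfloor(\log T)^{1/3}\rfloor .
\]
Then $2^{k^2}$ and $\#\mathcal{N}_k$ are $T^{o(1)}$, while $k/\log\log T\to\infty$.

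A function of $\omega$, depending also on $T$ and on auxiliary parameters, is \emph{tame} if for all $m$ and $\epsilon>0$ its derivatives of order $0,\dots,m$ are uniformly $\OO(T^\epsilon)$. By Lemmas \ref{lem:W} and \ref{lem:reg}, $\T(c)$, $w(c)$ and $A_n(c)$ are tame.

Take $\chi\in C_c^\infty((-1,1),[0,1])$ equal to $1$ on $[-1/2,1/2]$. For two $r$-tuples, put
\[
\Theta=\T(\bc)-\T(\bc'),\qquad\chi_\nu=\chi\big(\varepsilon_0^{-1}2^{k^2+k+2}\,\partial_\nu\Theta\big),\qquad\chi_{\bc,\bc'}=\prod_{\nu\text{ of level }k}\chi_\nu .
\]
By \eqref{eq:variation}, $\chi_{\bc,\bc'}(\omega)\neq0$ implies $\bc\sim_k\bc'$.

\begin{lemma}\label{lem:ibp}
If $b$ is tame and $|t|\geq T^{1/2}$, then uniformly,
\[
\E\big[b\,(1-\chi_{\bc,\bc'})\,e^{-it\Theta}\big]=\OO(T^{-\infty}).
\]
\end{lemma}

\begin{proof}
Order the indices of level $k$, and write
\[
1-\chi_{\bc,\bc'}=\sum_\nu(1-\chi_\nu)\prod_{\nu'<\nu}\chi_{\nu'}.
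\]
There are $T^{o(1)}$ terms. Each is tame, being a product of $T^{o(1)}$ tame functions bounded by $1$. On the support of the term of index $\nu$, we have $|\partial_\nu\Theta|\geq T^{-o(1)}$. We integrate by parts in $\omega_\nu$. There is no boundary term, since the density is smooth and compactly supported. Each integration gains a factor $T^{-1/2+o(1)}$.
\end{proof}

\begin{proposition}\label{prop:moments}
Let $\mathcal{C}$ be a non-random set of scattered geodesics of size at most $A\log T$, and let $(b_c)$ be a tame family. For all $r\geq1$ and $\epsilon>0$, uniformly in $\mathcal{C}$ and $|t|\geq T^{1/2}$,
\[
\E\Big|\sum_{c\in\mathcal{C}}b_c\,w(c)\,e^{-it\T(c)}\Big|^{2r}=\OO(T^\epsilon).
\]
\end{proposition}

\begin{proof}
Expand the power as a sum over pairs $(\bc,\bc')$, and insert $1=\chi_{\bc,\bc'}+(1-\chi_{\bc,\bc'})$. By \eqref{eq:size}, the number of pairs is polynomial in $T$. So by Lemma \ref{lem:ibp} the terms with $1-\chi_{\bc,\bc'}$ contribute $\OO(T^{-\infty})$. For every $\omega$, the other terms are bounded by Proposition \ref{prop:cluster} with $\tau=A\log T$. They contribute at most $T^{o(1)}\tau^{C(1+\tau/k)}=T^{o(1)}$.
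\end{proof}

\section{Parametrix beyond the abscissa of convergence}\label{sec:param}

From now on, constants may depend on $\omega$, except under the expectation over $\omega$. Define matrices $D_{n,m}$ by
\[
D_{n,m}(z)_{ij}=\sum_{c\in\SG_{ij},\ |c|=m}A_n(c)w(c)e^{-z\T(c)} .
\]

\subsection{The Lindel\"of bound}

\begin{proof}[Proof of Theorem \ref{thm:lindelof}]
Let $T$ run over the powers of $2$, and let
\[
Q_T=\{\sigma+it\ |\ 0\leq\sigma\leq\beta,\ T/2\leq t\leq4T\}.
\]

\textbf{1.} We show that almost surely, for all $A,\beta,n,\epsilon$,
\begin{equation}\label{eq:blocks}
\|D_{n,m}(z)\|\leq CT^\epsilon e^{-\sigma m/2}\quad\text{for }z\in Q_T,\ m\leq A\log T .
\end{equation}
It suffices to treat countably many values of $(A,\beta,n,\epsilon)$, so we fix them. By \eqref{eq:size} and Lemma \ref{lem:reg}, the functions $b_c=A_n(c)e^{\sigma(|c|/2-\T(c))}$ are tame. By Proposition \ref{prop:moments} with $r$ large and Markov's inequality, for each $z$ and $m$ the event $e^{\sigma m/2}\|D_{n,m}(z)\|>T^\epsilon$ has probability $\OO(T^{-\infty})$. The function $e^{\sigma m/2}D_{n,m}$ is $T^C$-Lipschitz on $Q_T$, with $C$ not random. So it is enough to control it at polynomially many points, and \eqref{eq:blocks} follows from the Borel--Cantelli lemma.

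\textbf{2.} Fix such an $\omega$. Let $\alpha>0$ and $\beta>\delta_g-d/2+1$. Take an integer $N\geq(d+1)\beta/\alpha$, let $A\geq4N$, and put
\[
P(z)=\sum_{n<N}\ \sum_{m\leq A\log T}s^{-n}D_{n,m}(z).
\]
By \eqref{eq:MS} and \eqref{eq:blocks}, $\Phi-P=\OO(T^d)$ on $Q_T$. On the side $\sigma=\beta$ we use \eqref{eq:param}. The series $\sum w(c)e^{-(\beta-1)\T(c)}$ converges, and $A_n(c)e^{-\T(c)}=\OO(e^{-|c|/4})$. So the terms with $|c|>A\log T$ contribute $\OO(T^{-N})$, and $\Phi-P=\OO(T^{d-N})$ on that side.

Let $z_0=\sigma_0+it_0$, with $\alpha\leq\sigma_0\leq\beta$ and $3T/4\leq t_0\leq3T$. The function
\[
(\Phi-P)(z)\,T^{Nz/\beta}\,e^{(z-z_0)^2}
\]
is holomorphic on $Q_T$, and it is $\OO(T^d)$ on the four sides. By the maximum principle, $(\Phi-P)(z_0)=\OO(T^{d-N\sigma_0/\beta})=\OO(T^{-1})$.

We now use \eqref{eq:blocks} to discard from $P$ the terms with $n\geq1$ or $m>\tau$. For $0\leq\tau\leq A\log T$, $\alpha\leq\sigma\leq\beta$ and $3T/4\leq t\leq3T$, this gives
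\begin{equation}\label{eq:short}
\Phi(z)=\sum_{m\leq\tau}D_{0,m}(z)+\OO\big(T^{\epsilon-1}+T^\epsilon e^{-\sigma\tau/2}\big).
\end{equation}
The two claims of the theorem are the cases $\tau=0$ and $\tau=\lambda\log t$.
\end{proof}

\subsection{Approximation in mean square}
On average over the frequency, a bounded number of geodesics is enough.

\begin{proposition}\label{prop:mean}
Almost surely, for every compact set $\mathcal{K}\subset\C_+$,
\[
\lim_{m_0\to\infty}\limsup_{T\to\infty}\frac1T\int_T^{2T}\sup_{z\in\mathcal{K}}\Big\|\Phi(z+it)-\sum_{m\leq m_0}D_{0,m}(z+it)\Big\|^2dt=0 .
\]
\end{proposition}

\begin{proof}
We may again assume that $T$ is a power of $2$. For $\Theta=\T(c)-\T(c')$, let $e_T(\Theta)=T^{-1}\int_T^{2T}e^{-it\Theta}dt$. By Lemma \ref{lem:ibp},
\[
\E\big[(1-\chi_{c,c'})|e_T(\Theta)|^2\big]=\frac1{T^2}\iint\E\big[(1-\chi_{c,c'})e^{-i(t-t')\Theta}\big]dt\,dt'=\OO(T^{-1/2}).
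\]
Choose $\lambda>0$ so small that there are $\OO(T^{1/16})$ geodesics with $|c|\leq\lambda\log T$. By Cauchy--Schwarz, the quantity
\[
R_T=\sum_{|c|,|c'|\leq\lambda\log T}(1-\chi_{c,c'})|e_T(\Theta)|
\]
has expectation $\OO(T^{-1/8})$. So almost surely $R_T\to0$.

Let $\mathcal{K}'\subset\{\Re z\geq\alpha\}$, $\alpha>0$, be a compact neighbourhood of $\mathcal{K}$. Take $z\in\mathcal{K}'$ and $2\leq m\leq\lambda\log T$. Expanding the square and using Proposition \ref{prop:cluster} with $r=1$,
\[
\frac1T\int_T^{2T}\|D_{0,m}(z+it)\|^2dt\leq Ce^{-\alpha m}\big(m^{C(1+m/k)}+R_T\big)\leq Ce^{-\alpha m/2}.
\]
The last inequality holds for large $T$, uniformly in $m$, because $(\log m)/k\to0$. The supremum of a holomorphic function on $\mathcal{K}$ is bounded by a multiple of its $L^2(\mathcal{K}')$ norm, so the same bound holds with a supremum over $\mathcal{K}$ inside the integral. We sum over $m_0<m\leq\lambda\log T$ with Minkowski's inequality, and conclude by \eqref{eq:short}.
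\end{proof}

\section{Applications}\label{sec:appl}

We now fix a metric for which Lemma \ref{lem:indep} and Proposition \ref{prop:mean} hold. Probabilities no longer refer to $\omega$.

\subsection{A random Dirichlet series}
Let $(\zeta_c)$ be uniformly distributed on the unit circle, and independent except for the relations $\zeta_{\bar c}=\zeta_c$. Put
\[
\bL_{ij}(z)=\sum_{c\in\SG_{ij}}\zeta_c\,w(c)e^{-z\T(c)},\qquad\bL^\alpha(z)=(\alpha/C_g)^{1/2}\,\bL(\alpha z).
\]
By Lemma \ref{lem:sumrule}, the series converges in mean square, for the supremum norm on any compact subset of $\C_+$. The matrix $\bL$ is symmetric, its entries on and above the diagonal are independent, and its law is invariant under vertical translations.

\begin{theorem}\label{thm:law}
Let $t$ be uniformly distributed in $[T,2T]$. In the sense of convergence in law of holomorphic functions on relatively compact open subsets of $\C_+$,
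\[
\Phi(\cdot+it)\to\bL\quad(T\to\infty),\qquad\qquad\bL^\alpha\to\bG\quad(\alpha\to0).
\]
In both limits, the supremum norms on compact sets stay bounded in mean square.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:indep} and the Kronecker--Weyl theorem, any finite family of phases $e^{-it\T(c)}$ converges in law to the corresponding family of $\zeta_c$. Together with Proposition \ref{prop:mean}, this gives the first limit and its mean square bound.

In a diagonal entry of $\bL$, each unoriented geodesic appears twice. By Lemma \ref{lem:sumrule} and summation by parts,
\[
\E\,\bL^\alpha_{ij}(z)\overline{\bL^\alpha_{ij}(z')}=\frac{(1+\delta_{ij})\alpha}{C_g}\sum_{c\in\SG_{ij}}w(c)^2e^{-\alpha(z+\overline{z'})\T(c)}\longrightarrow\frac{1+\delta_{ij}}{z+\overline{z'}}
\]
locally uniformly, while $\E\,\bL^\alpha_{ij}(z)\bL^\alpha_{ij}(z')=0$. Each term of the series is $\OO(\alpha^{1/2})$, so Lindeberg's theorem gives the convergence of the finite dimensional laws. The variances are locally bounded. This gives the mean square bound, and then tightness by Montel's theorem.
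\end{proof}

To count zeroes, we also need lower bounds on the determinants.

\begin{lemma}\label{lem:right}
There are $\beta_0>\delta_g-d/2$, $\T^0\in\R$ and $C>0$ such that $|\det\bL(z)|\geq e^{-\sigma\T^0}/C$ for $\sigma=\Re z\geq\beta_0$, whatever the values of the phases $\zeta_c=\zeta_{\bar c}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:indep}, the least sojourn time $\T_{ij}$ in $\SG_{ij}$ is attained by a single unoriented geodesic $c_{ij}$. As $\sigma\to\infty$, uniformly in the phases,
\[
\bL_{ij}(z)=e^{-z\T_{ij}}\big((1+\delta_{ij})\zeta_{c_{ij}}w(c_{ij})+o(1)\big).
\]
Let $\T^0$ be the minimum of $\sum_i\T_{i\varpi(i)}$ over the permutations $\varpi$. By Lemma \ref{lem:indep} again, all the minimizers have the same multiset of unordered pairs $\{i,\varpi(i)\}$. So they have the same cycles up to orientation, hence the same sign. They contribute the same leading term to the determinant, and there is no cancellation.
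\end{proof}

\begin{lemma}\label{lem:small}
The quantity $\E|\det\bL^\alpha(1)|^{-3/2}$ is finite for every $\alpha>0$, and it is bounded as $\alpha\to0$.
\end{lemma}

\begin{proof}
An entry of $\bL^\alpha(1)$ is an infinite sum $\sum v_c\zeta_c$ over unoriented geodesics, with $v_c>0$. Its characteristic function at $u\in\C$ is $\prod J_0(v_c|u|)$. The Bessel function satisfies $|J_0(x)|\leq(1+x^2/C)^{-1/4}$ for some $C$. Split the geodesics into five groups, in each of which $\sum v_c^2\geq v>0$. The characteristic function is then bounded by $(1+v|u|^2/C)^{-5/4}$, which is integrable. So the entry has a density bounded by $C/v$. As $\alpha\to0$, $\sum v_c^2$ has a positive limit and $\max v_c\to0$, so $v$ can be chosen independent of $\alpha$.

The determinant is the product of the ratios of consecutive leading principal minors. The $l$-th ratio is the $l$-th diagonal entry, minus a function of the off-diagonal entries and of the previous diagonal entries. We integrate successively over the diagonal entries, from the last to the first. Each step gives a bounded factor, because $|u|^{-3/2}$ is locally integrable on $\C$.
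\end{proof}

\subsection{The zeroes}
We use the following form of Jensen's inequality. If $U\subset\C$ is a bounded domain, $\mathcal{K}\subset U$ is compact and $z_0\in U$, there is $C$ such that every holomorphic $f$ on $U$ satisfies
\begin{equation}\label{eq:jensen}
\#\{z\in\mathcal{K}\ |\ f(z)=0\}\leq C\log\big(\sup\nolimits_U|f|\big/|f(z_0)|\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Xi(g)$ be the zero process of $\det\bL$.

\textbf{1.} \emph{Parts} (III) \emph{and} (IV). Almost surely, neither $\det\bL$ nor $\det\bG$ vanishes identically. By Theorem \ref{thm:law} and Hurwitz's theorem, we have the convergences in law
\begin{equation}\label{eq:pp}
\mathcal{Z}-it\to\Xi(g)\quad(T\to\infty),\qquad\alpha^{-1}\Xi(g)\to\Xi_\kappa\quad(\alpha\to0).
\end{equation}
By \eqref{eq:param} and Lemma \ref{lem:right} with $\zeta_c=e^{-it\T(c)}$, the number $|\det\Phi(\beta_0+it)|$ is bounded below for large $t$. We apply \eqref{eq:jensen} with $z_0=\beta_0$ in the first limit. In the second limit we apply it with $z_0=1$, using Lemma \ref{lem:small}. With the mean square bounds of Theorem \ref{thm:law}, we find that in both limits all the moments of the number of points in a compact set stay bounded. So all the correlation measures converge in \eqref{eq:pp}. This is (III).

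Let $u=(1-z)/(1+z)$. Comparing covariances shows that
\begin{equation}\label{eq:cayley}
\frac{1+z}{\sqrt2}\,\bG(z)\quad\text{has the same law as}\quad\sum_{p\geq0}\bG_p\,u^p,
\end{equation}
where the $\bG_p$ are independent symmetric complex Gaussian matrices whose entries have variance $1+\delta_{ij}$. Peres and Vir\'ag \cite{PV} proved that, for $\kappa=1$, the zeroes of this power series form the determinantal process of the Bergman kernel of the unit disc. That kernel is conformally covariant, and for $\C_+$ it is $\pi^{-1}(z+\overline{z'})^{-2}$. This is (IV).

\textbf{2.} \emph{The counting function.} By translation invariance, the intensity of $\Xi(g)$ has the form $\mu(d\sigma)\otimes dt$. The measure $\mu$ is locally finite on $(0,\infty)$, and it vanishes on $[\beta_0,\infty)$ by Lemma \ref{lem:right}.

Let us check that $\mu$ has no atom. Fix $\sigma>0$ and $R>0$. Suppose that $\det\bL$ vanishes on the segment $\sigma+i[0,1]$, and that its derivative is bounded by $R$ there. Then $|\det\bL|\leq R/n$ at one of the points $\sigma+il/n$, $1\leq l\leq n$. By Lemma \ref{lem:small} and invariance, this has probability $\OO(n(R/n)^{3/2})$. Letting $n\to\infty$ and then $R\to\infty$, we get $\mu(\{\sigma\})=0$.

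Take $f_1\in C_c((0,\infty))$ and $f_2\in C_c((-1,1))$, both non-negative, with $\int f_2=1$. The convergence of the first correlation measure, summed over dyadic intervals, gives
\[
\frac1T\int_0^T\sum_{z\in\mathcal{Z}}f_1(\Re z)f_2(\Im z-t)\,dt\longrightarrow\int f_1\,d\mu .
\]
Up to $\OO(1)$, the integral on the left lies between the sums of $f_1(\Re z)$ over $0\leq\Im z\leq T-1$ and over $0\leq\Im z\leq T+1$. Since $\mu$ has no atom, the formula in (I) follows, with the continuous function $n_g(\alpha)=\mu([\alpha,\infty))$.

\textbf{3.} \emph{Part} (II). The matrix $\bG(z)$ has the law of $\sigma^{-1/2}\bG(1)$. So the intensity of $\Xi_\kappa$ is
\[
\frac1{2\pi}(\partial_\sigma^2+\partial_t^2)\,\E\log|\det\bG(z)|=\frac{1}{2\pi}\partial_\sigma^2\Big(-\frac\kappa2\log\sigma\Big)=\frac{\kappa}{4\pi\sigma^2}.
\]
The mean number of points of $\alpha^{-1}\Xi(g)$ in $[1,2]+i[0,1]$ is $\alpha\mu([\alpha,2\alpha])$. By step 1, it tends to $\kappa/8\pi$, and it is therefore bounded on $(0,\infty)$. By dominated convergence,
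\[
\alpha\,n_g(\alpha)=\sum_{l\geq0}2^{-l}\cdot2^l\alpha\,\mu([2^l\alpha,2^{l+1}\alpha])\longrightarrow\frac{\kappa}{4\pi}.
\]

\textbf{4.} \emph{Strict monotonicity.} Let $0<\sigma<\delta_g-d/2$, and suppose that $\sigma$ is not in the support of $\mu$. Then almost surely $\det\bL$ has no zero in some fixed disc $D$ centred at $\sigma$. Let $U\subset\subset\C_+$ be a domain containing $D$ and $\beta_0$. By Lemma \ref{lem:sumrule}, there is $R$ with the following property: for every finite set $\mathcal{F}$ of unoriented geodesics, with probability at least $1/2$, the entries of the subseries of $\bL$ over $c\notin\mathcal{F}$ are bounded by $R$ on $U$.

The series $\sum_{\SG_{ij}}w(c)e^{-\sigma\T(c)}$ diverge, and their terms are bounded. So for $\mathcal{F}$ large, as the phases vary, the value at $\sigma$ of each entry of the sum over $\mathcal{F}$ covers the disc of radius $R$. The entries with $i\leq j$ involve disjoint sets of phases. Hence there is $R'$ such that for every $\epsilon>0$, with positive probability,
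\[
\sup\nolimits_U\|\bL\|\leq R'\quad\text{and}\quad\|\bL(\sigma)\|\leq\epsilon .
\]
We obtain a sequence of realizations of $\det\bL$ that are uniformly bounded on $U$, have no zero in $D$, and tend to $0$ at $\sigma$. By the theorems of Montel and Hurwitz, a subsequence tends to $0$ on all of $U$. This contradicts Lemma \ref{lem:right} at $\beta_0$, and completes the proof of (I).
\end{proof}

\appendix
\section{Truncations of the Circular Orthogonal Ensemble}\label{app}

Krishnapur \cite{Kri} expressed the limiting eigenvalue process of truncated Haar unitary matrices through a Gaussian matrix power series. We include the symmetric analogue, which is only needed to interpret Theorem \ref{thm:main}.

\begin{lemma}
Let $V$ be an $N\times N$ matrix from the Circular Orthogonal Ensemble, and let $V'$ be obtained by deleting its first $\kappa$ rows and columns. As $N\to\infty$, the eigenvalues of $V'$ in the open unit disc converge in law to the image of $\Xi_\kappa$ under $z\mapsto(1-z)/(1+z)$.
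\end{lemma}

\begin{proof}
For $|u|<1$, the $\kappa\times\kappa$ corner of $(V-u)^{-1}=\sum_{p\geq1}u^{p-1}V^{-p}$ has determinant $\det(V'-u)/\det(V-u)$. We can write $V^{-1}=O^T\operatorname{diag}(e^{i\vartheta_l})\,O$, with $O$ Haar orthogonal and independent of the $\vartheta_l$. The first $\kappa$ columns of $O$ can be realized as $X(X^TX)^{-1/2}$, where $X$ is a standard real Gaussian $N\times\kappa$ matrix. So the eigenvalues of $V'$ in the disc are the zeroes of $\det\sum_{p\geq1}u^{p-1}S_p$, where
\[
(S_p)_{ij}=N^{-1/2}\sum_lX_{li}X_{lj}\,e^{ip\vartheta_l}.
\]
It is classical that $\E|\Tr V^p|^2\leq2p$ \cite{Haa}. Given the $\vartheta_l$, the mean of $(S_p)_{ij}$ is $\delta_{ij}N^{-1/2}\Tr V^{-p}$. The covariances and pseudo-covariances of $(S_p)_{ij}$ and $(S_{p'})_{ij}$ are $(1+\delta_{ij})N^{-1}\Tr V^{\pm p'-p}$, and different entries with $i\leq j$ are uncorrelated. By the central limit theorem, $(S_p)_{p\geq1}$ converges in law to the sequence $(\bG_{p-1})_{p\geq1}$ of \eqref{eq:cayley}. The bound $\E|(S_p)_{ij}|^2\leq2+2p$ gives tightness of the power series, and Hurwitz's theorem concludes.
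\end{proof}

\begin{thebibliography}{BDIM22}
\bibitem[Bon15a]{Bon} Y. Bonthonneau. Resonance-free regions for negatively curved manifolds with cusps. arXiv:1505.02600. The numbering we use is that of the preprint.
\end{thebibliography}

\end{document}
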